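\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\O}{{\mathscr O}}
\newcommand{\E}{{\mathscr E}}
\newcommand{\F}{{\mathscr F}}
\newcommand{\G}{{\mathscr G}}
\renewcommand{\H}{{\mathscr H}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\D}{{\overline\Delta}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Gromov's Oka principle for pseudogroups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
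We prove an Oka principle for submersions that are equivariant with respect to a holomorphic pseudogroup $\Gamma$. It says that every formal $\Gamma$-foliation of a Stein manifold is homotopic to a holomorphic one, provided the local models occur in $\Gamma$-foliations of affine space. It follows that Haefliger's topological obstruction is the only obstruction to the existence of nonsingular holomorphic foliations on Stein manifolds, in every codimension. It also follows that every formal complex contact structure on a Stein manifold is homotopic to a holomorphic contact structure, and that the Oka principle holds for submersions equivariant under free proper actions of discrete groups. The analytic core is a Runge theorem: after an arbitrarily small change of coordinates, a nonsingular holomorphic foliation near a compact convex subset of $\C^n$ extends to all of $\C^n$.
\end{abstract}

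\maketitle

\section{Introduction}
\label{s:intro}

\noindent
The Oka principle asserts that many analytic problems on a Stein manifold can be solved as soon as their continuous counterparts can. Grauert established it for maps into homogeneous spaces, and Gromov \cite{Gromov1989} for a much wider class of targets. Forstneri\v c \cite{Forstneric2003} proved it for submersions to $\C^q$ from Stein manifolds of dimension greater than $q$, and so obtained holomorphic foliations with trivial, or more generally flat, normal bundle. Our general reference is \cite{Forstneric2017}.

The study of the Oka principle in the presence of symmetry goes back to Heinzner and Kutzschebauch \cite{HK1995}. Kutzschebauch, L\'arusson, and Schwarz carried it into Gromov's setting in \cite{KLS2021}, and proved a parametric version in \cite{KLS2025}. In these papers the symmetries form a reductive group acting on the whole target. Many geometric structures are governed by symmetries of a looser kind. A foliation, a contact structure, or an affine structure is a collection of local submersions to a model manifold $Y$ that agree up to local symmetries of $Y$. It is thus a submersion equivariant with respect to a pseudogroup.

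On open smooth manifolds, Haefliger \cite{Haefliger1971}, building on work of Gromov and Phillips, reduced the existence of such structures to homotopy theory. Our aim is to do the same for holomorphic structures on Stein manifolds. The difficulty is the lack of an approximation theorem. Even on a ball, a foliation need not be defined by a single submersion, and approximating its defining forms destroys integrability. For contact structures, Forstneri\v c \cite{Forstneric2020} obtained a solution on a subdomain diffeotopic to the given manifold and left open whether the whole manifold can be reached.

In Section \ref{s:pseudogroups}, we recall the notion of a $\Gamma$-foliation for a pseudogroup $\Gamma$ on $Y$, and that of a formal $\Gamma$-foliation, its topological counterpart. We call $\Gamma$ \emph{$n$-entire} if every point of $Y$ is a value of a chart of some $\Gamma$-foliation of $\C^n$. Every pseudogroup on $\C^q$ is $n$-entire for all $n\geq q$. Section \ref{s:extension} sets up the appropriate notion of approximation, and Section \ref{s:Runge} contains the Runge theorem. In Section \ref{s:Oka}, we deduce the following result.

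\begin{theorem*}
Let $\Gamma$ be an $n$-entire pseudogroup on a complex manifold $Y$ of dimension $q\leq n$. Let $X$ be a Stein manifold of dimension $n$. Then every formal $\Gamma$-foliation of $X$ is homotopic to a holomorphic $\Gamma$-foliation $\F'$ of $X$.

Suppose that the formal $\Gamma$-foliation is a holomorphic $\Gamma$-foliation $\F$ on a neighbourhood of an $\O(X)$-convex compact set $K$. Then we can arrange that $\F'=\theta^*\F$ near $K$, where $\theta$ is an injective holomorphic map on a neighbourhood of $K$, as close to the identity on $K$ as we wish.

Conversely, if both conclusions hold for $X=\C^n$, then $\Gamma$ is $n$-entire.
\end{theorem*}

Section \ref{s:applications} is devoted to applications. A complex subbundle of the tangent bundle of a Stein manifold is homotopic to the tangent bundle of a holomorphic foliation if and only if its normal bundle is that of a continuous Haefliger cocycle. On a Stein threefold this condition always holds. Every formal complex contact structure on a Stein manifold is homotopic to a holomorphic one, so a Stein threefold is a contact manifold if and only if its first Chern class is even. To our knowledge, these statements are new. We also obtain an equivariant Oka principle for submersions under discrete groups, finite or infinite, and an Oka principle for cocycles with no rank condition.

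The passage from the Runge theorem to the Main Theorem follows the scheme of \cite{Forstneric2003}, and Forstneri\v c's splitting lemma is used throughout. The new ingredient is Lemma \ref{l:radial}. Using an explicit local biholomorphism of $\C^n$, it converts extension along two families of tilted strips into extension in the direction halfway between them. This makes an induction on dimension possible. The idea of first going out along walls and then filling in the regions between them comes from Alarc\'on and Forstneri\v c's work on maps from Riemann surfaces \cite{AF}. That a hypothesis at single points should suffice is in line with the recent local characterisations of the Oka property for ordinary maps \cite{ADGWX}, which we do not use.

We do not prove a parametric version of the Main Theorem, and our result for groups concerns free actions only.

\section{Entire pseudogroups}
\label{s:pseudogroups}

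\noindent
Let $Y$ be a complex manifold of dimension $q\geq1$ and let $\Gamma$ be a pseudogroup of biholomorphisms between open subsets of $Y$. Following \cite{Haefliger1971}, a $\Gamma$-\emph{cocycle} on a topological space consists of an open cover $(U_i)$, continuous maps $f_i:U_i\to Y$, and, for each $x\in U_i\cap U_j$, the germ $\gamma_{ij}(x)$ at $f_j(x)$ of an element of $\Gamma$. We require that $\gamma_{ij}\gamma_{jk}=\gamma_{ik}$, and that locally on $U_i\cap U_j$, the germs $\gamma_{ij}(x)$ come from a single $\gamma\in\Gamma$ with $f_i=\gamma\circ f_j$. An isomorphism between two cocycles is a cocycle on the disjoint union of their covers that extends both. Cocycles can be pulled back by continuous maps and glued along isomorphisms over open sets. The bundles $f_i^*TY$, glued by the derivatives of the $\gamma_{ij}$, form the \emph{normal bundle} $\nu$ of the cocycle. A homotopy of cocycles on $X$ is a cocycle on $X\times[0,1]$.

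A cocycle on a complex manifold $X$ is \emph{holomorphic} if the $f_i$ are. If they are holomorphic submersions, we call the cocycle a (holomorphic) $\Gamma$-\emph{foliation}, and we call the maps $f_i$ and their compositions with elements of $\Gamma$ its \emph{charts}. Since submersions are open, the charts determine the $\gamma_{ij}$, and an isomorphism of $\Gamma$-foliations is unique if it exists. We identify isomorphic $\Gamma$-foliations. They form a sheaf, and they can be pulled back by local biholomorphisms, and more generally by holomorphic maps transverse to the leaves.

A \emph{formal} $\Gamma$-\emph{foliation} of $X$ is a $\Gamma$-cocycle together with a continuous, complex linear bundle epimorphism $\phi:TX\to\nu$. A homotopy of formal $\Gamma$-foliations is a cocycle on $X\times[0,1]$ with an epimorphism from the pullback of $TX$ onto its normal bundle. A $\Gamma$-foliation is regarded as a formal one by taking $\phi=(df_i)$. A formal $\Gamma$-foliation that arises in this way on some open set is said to be holomorphic there.

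\begin{example}
\label{e:basic}
(a) If $\Gamma$ consists of all biholomorphisms between open subsets of $\C^q$, then a $\Gamma$-foliation is a nonsingular holomorphic foliation of codimension $q$. We call the $\Gamma$-cocycles \emph{Haefliger cocycles} of codimension $q$.

(b) Let $\Gamma$ be the pseudogroup of contact transformations of $\C^{2m+1}$. By Darboux's theorem, a $\Gamma$-foliation of a manifold of dimension $2m+1$ is a holomorphic contact structure.

(c) Let $Y$ be connected and let $\Gamma$ be generated by a group $G$ of automorphisms of $Y$. By the identity theorem, the $\gamma_{ij}$ are locally constant maps to $G$. A $\Gamma$-cocycle on $X$ is therefore a covering $P\to X$ with group $G$ together with a continuous $G$-map $P\to Y$. It is a $\Gamma$-foliation when this map is a holomorphic submersion.
\end{example}

For $n\geq q$, we say that $\Gamma$ is $n$-\emph{entire} if for every $y\in Y$, there is a $\Gamma$-foliation of $\C^n$ with a chart that takes the value $y$.

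\begin{proposition}
\label{p:entire}
\begin{enumerate}
\item If $\Gamma$ is $n$-entire, then it is $(n+1)$-entire.
\item If every point of $Y$ is in the image of a holomorphic submersion $\C^n\to Y$, then every pseudogroup on $Y$ is $n$-entire.
\item If $\Gamma$ is $n$-entire, then every $\Gamma$-foliation of an $n$-dimensional manifold is locally of the form $\psi^*\E$, where $\E$ is a $\Gamma$-foliation of $\C^n$ and $\psi$ is a biholomorphism onto an open subset of $\C^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), pull back by a linear projection. Part (2) is clear. For (3), note that by the rank theorem, two germs of submersions to $Y$ from $n$-dimensional manifolds with the same value differ by a biholomorphism of the sources.
\end{proof}

Part (2) applies, for all $n\geq q$, to $\C^q$, to projective spaces and flag manifolds, and to complex tori. We record two standard facts about homotopies.

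\begin{lemma}
\label{l:homotopy}
Let $\bF$ be a formal $\Gamma$-foliation of $X$ and let $K\subset X$ be compact.
\begin{enumerate}
\item A homotopy of $\bF$ over a neighbourhood of $K$ agrees near $K$ with a homotopy of $\bF$ over $X$.
\item Let $\bF'$ be a formal $\Gamma$-foliation of an open set $U\supset K$. Let $r_s:U\to U$ be a smooth homotopy with $r_0=\id$ and $r_s=\id$ on a fixed neighbourhood of $K$. If $\bF=\bF'$ on an open set containing $r_1(U)$, then $\bF\vert U$ and $\bF'$ are joined by a homotopy that is constant near $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Pull the homotopy back by $(x,s)\mapsto(x,\chi(x)s)$, where $\chi$ is a cut-off function equal to $1$ near $K$, and use the constant homotopy off the support of $\chi$.

(2) Parallel transport along the paths $s\mapsto r_s(x)$ gives complex linear isomorphisms $\lambda_s:TU\to r_s^*TU$. Pull back $\bF$ and $\bF'$ by the pairs $(r_s,\lambda_s)$. The two resulting homotopies are constant near $K$ and have the same end.
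\end{proof}

\section{Approximate extension}
\label{s:extension}

\noindent
In this section and the next, $\Gamma$ is $n$-entire, all source manifolds have dimension $n$, and \emph{foliation} means $\Gamma$-foliation. Distances are measured in some Riemannian metric, the choice of which does not matter on compact sets.

Let $\F$ be a foliation of an open set $W$, let $K\subset W$ be compact, and let $V$ be any set containing $K$. We say that $\F$ \emph{extends approximately from $K$ to $V$} if the following holds. For every compact $L$ with $K\subset L\subset V$ and every $\eta>0$, there are a foliation $\F'$ of a neighbourhood of $L$ and a local biholomorphism $\theta$ from a neighbourhood of $K$ into $W$ such that
\[ \F'=\theta^*\F \text{ near } K \qquad\text{and}\qquad d(\theta,\id)<\eta \text{ on } K. \]
The notion is invariant under biholomorphisms and depends only on the germ of $\F$ along $K$. We shall use the first two parts of the next proposition without comment.

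\begin{proposition}
\label{p:extension}
\begin{enumerate}
\item If $\F$ extends approximately from $K$ to $V$, then it does so from $K_1$ to $V_1$ whenever $K_1\subset K$ is compact and $K_1\subset V_1\subset V$.
\item Suppose that $\F$ extends approximately from $K$ to a compact set $L$, and that every foliation near $L$ extends approximately from $L$ to $V$. Then $\F$ extends approximately from $K$ to $V$.
\item If $\F$ is a foliation of an open set $W\subset\C^n$, then every point of $W$ is the centre of a closed ball from which $\F$ extends approximately to $\C^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) is immediate.

(2) Choose $\F'$ near $L$ with $\F'=\theta^*\F$ on a neighbourhood $U$ of $K$. Then choose $\F''$ with $\F''=\theta'^*\F'$ near $L$ and $\theta'$ so close to the identity that $\theta'(K)\subset U$. We have $\F''=(\theta\circ\theta')^*\F$ near $K$.

(3) Write $\F=\psi^*\E$ near the point, as in Proposition \ref{p:entire}(3). The image under $\psi$ of a small open ball about the point is convex, hence Runge. If $n\geq2$, the Anders\'en-Lempert theorem \cite{AL1992} says that on this ball, $\psi$ is a locally uniform limit of automorphisms $\Psi$ of $\C^n$. If $n=1$, it is a limit of entire functions $\Psi$ without critical points, as we see by approximating $\log\psi'$ by polynomials. Near a smaller closed ball, $\Psi^*\E=(\psi^{-1}\circ\Psi)^*\F$.
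\end{proof}

A \emph{Stein compact} is a compact set with a basis of Stein neighbourhoods. Compact sets $A$ and $B$ form a \emph{Cartan pair} if $A\cup B$ and $A\cap B$ are Stein compacts and $\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$. Forstneri\v c's splitting lemma \cite[Theorem 4.1]{Forstneric2003} says the following. Fix a Cartan pair $(A,B)$ and a neighbourhood of $A\cap B$. If $\theta$ is an injective holomorphic map on this neighbourhood, sufficiently close to the identity, then there are injective holomorphic maps $\alpha$ near $A$ and $\beta$ near $B$ with $\theta\circ\beta=\alpha$ near $A\cap B$. The distances of $\alpha$ and $\beta$ from the identity tend to zero with that of $\theta$.

\begin{lemma}
\label{l:gluing}
Let $(A,B)$ be a Cartan pair. Let $\tilde A\supset A$, $\tilde B\supset B$, and $\tilde C\supset A\cap B$ be open, with $\tilde C\subset\tilde A\cap\tilde B$. For every $\eta>0$, there is $\kappa>0$ with the following property. Let $\F$ and $\G$ be foliations of $\tilde A$ and $\tilde B$, respectively. Suppose that $\G=\theta^*\F$ on $\tilde C$ for a local biholomorphism $\theta:\tilde C\to\tilde A$ with $d(\theta,\id)<\kappa$. Then there is a foliation near $A\cup B$ that equals $\alpha^*\F$ near $A$, where $\alpha$ is an injective holomorphic map with $d(\alpha,\id)<\eta$ on $A$.
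\end{lemma}

\begin{proof}
If $\kappa$ is small, the Cauchy estimates show that $\theta$ is injective on a fixed smaller neighbourhood of $A\cap B$. The splitting lemma then gives $\alpha$ and $\beta$ with $\alpha(A)\subset\tilde A$, $\beta(B)\subset\tilde B$, and $d(\alpha,\id)<\eta$ on $A$. Near $A\cap B$,
\[ \beta^*\G=(\theta\circ\beta)^*\F=\alpha^*\F. \]
Hence $\alpha^*\F$ and $\beta^*\G$, restricted to sufficiently small neighbourhoods of $A$ and $B$, define a single foliation.
\end{proof}

\section{Runge property for pseudogroups}
\label{s:Runge}

\noindent
The purpose of this section is to prove the following theorem.

\begin{theorem}
\label{t:Runge}
Let $\Gamma$ be $n$-entire and let $K\subset\C^n$ be compact and convex. Every $\Gamma$-foliation of a neighbourhood of $K$ extends approximately from $K$ to $\C^n$.
\end{theorem}

We begin with a pair of entire functions of one variable. Write $\D_r$ for the closed disc of radius $r$ about $0$, and $\D=\D_1$. Let $\Pi(t)=t/\max(1,|t|)$ be the radial retraction of $\C$ onto $\D$. Set
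\begin{align*}
A_0&=\{u\in\C:|u|\leq2 \text{ or } 2|\Im u|\leq|\Re u|\},\\
B_0&=\{u\in\C:|u|\geq1 \text{ and } 4|\Im u|\geq|\Re u|\}.
\end{align*}
Then $A_0\cup B_0=\C$, the closures of $A_0\setminus B_0$ and $B_0\setminus A_0$ are disjoint, and $B_0$ does not meet the real axis.

\begin{lemma}
\label{l:functions}
There is a constant $c>0$ such that for every integer $N\geq2$, there are entire functions $p_+$ and $p_-$ with the following properties.
\begin{enumerate}
\item The derivative of $p_++p_-$ has no zeros.
\item $|2p_+(t)-\Pi(t)|\leq c/N$ if $t^N\in A_0$ or $\Im t^N\geq0$.
\item $|2p_-(t)-\Pi(t)|\leq c/N$ if $t^N\in A_0$ or $\Im t^N\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the complex error function
\[ w(u)=\frac2{\sqrt\pi}\int_0^\infty e^{-x^2+2ixu}\,dx. \]
It is entire, $w(0)=1$, and
\begin{equation}
\label{eq:w}
w(u)+w(-u)=2e^{-u^2}.
\end{equation}
Integration by parts gives $|w(u)|\leq2/|u|$ when $\Im u\geq0$. If $2|\Im u|\leq|\Re u|$, then $\Re u^2\geq\frac35|u|^2$. Let $S=A_0\cup\{\Im u\geq0\}$. By \eqref{eq:w}, there is a constant $c_0$ such that
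\[ |w(u)-1|\leq c_0|u| \ \text{ if } |u|\leq1, \qquad |w(u)|\leq c_0/|u| \ \text{ if } u\in S,\ |u|\geq1. \]
Define
\[ p_\pm(t)=\frac12\int_0^t w(\pm\zeta^N)\,d\zeta. \]
By \eqref{eq:w}, the derivative of $p_++p_-$ is $\exp(-t^{2N})$, which proves (1). The set $S$ is star-shaped about $0$. So if $\pm t^N\in S$, integration along the segment from $0$ to $t$ gives
\[ |2p_\pm(t)-\Pi(t)|\leq c_0\int_0^1\lambda^N\,d\lambda+c_0\int_1^\infty\lambda^{-N}\,d\lambda\leq\frac{3c_0}N. \]
Since $A_0=-A_0$, this proves (2) and (3).
\end{proof}

In the next lemma, we write points of $\C^n$ as $(x,t)$ with $x\in\C^{n-1}$ and $t\in\C$, and we let $\Pi(x,t)=(x,\Pi(t))$.

\begin{lemma}
\label{l:radial}
Let $L\subset\C^n$ be a Stein compact with $\Pi(L)\subset L$, and let $K=L\cap\{|t|\leq1\}$. Let $\F$ be a foliation of a neighbourhood $W$ of $K$. Let $v\in\C^{n-1}$ and put $e_\pm=(\pm v,1)$. Suppose that every nonempty slice $K\cap\{t=\tau\}$ with $|\tau|=1$ has a compact neighbourhood $M_\tau\subset W$ from which $\F$ extends approximately to $M_\tau+\C e_+$, and also to $M_\tau+\C e_-$. Then $\F$ extends approximately from $K$ to $L$.
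\end{lemma}

\begin{proof}
Let $\eta>0$. By compactness, there is $\epsilon\in(0,\eta/2)$ such that $W$ contains the $\epsilon$-neighbourhood of $K$ and the following holds. If $I$ is an arc of the unit circle of length at most $\epsilon$ and $K\cap\{t\in I\}$ is nonempty, then the $\epsilon$-neighbourhood of this set lies in the interior of some $M_\tau$.

Take $N\geq2$ with $\pi/N<\epsilon$ and $c(1+|v|)/N<\epsilon$. With $p_\pm$ as in Lemma \ref{l:functions}, define
\[ \Phi(x,t)=(x,0)+p_+(t)\,e_++p_-(t)\,e_-. \]
The Jacobian determinant of $\Phi$ is $p_+'+p_-'$, so $\Phi:\C^n\to\C^n$ is a local biholomorphism. We may also write
\begin{equation}
\label{eq:Phi}
\Phi(x,t)=(x,2p_+)+(p_--p_+)\,e_-=(x,2p_-)+(p_+-p_-)\,e_+.
\end{equation}

Let $A=L\cap\{t^N\in A_0\}$ and $B=L\cap\{t^N\in B_0\}$. Then $A\cup B=L$ and $K\subset A$. Every compact subset of $\C$ is a Stein compact, so $A\cap B$ is a Stein compact, and $(A,B)$ is a Cartan pair. On $A$, both (2) and (3) of Lemma \ref{l:functions} apply, so
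\begin{equation}
\label{eq:tame}
|\Phi-\Pi|<\epsilon \quad\text{on } A.
\end{equation}
In particular, $\Phi(A)\subset W$. Let $\tilde A=\Phi^{-1}(W)$. This neighbourhood of $A$ carries the foliation $\Phi^*\F$.

The set $B$ is the union of disjoint compact sets $B_1,\ldots,B_{2N}$, where $B_j$ lies over the sector $(j-1)\pi/N<\arg t<j\pi/N$. Consider a nonempty $B_j$. Its image $\Pi(B_j)$ lies in $K\cap\{t\in I\}$ for an arc $I$ of length $\pi/N$. So the $\epsilon$-neighbourhood of $\Pi(B_j)$ lies in the interior $M_j^\circ$ of one of the sets $M_\tau$, which we call $M_j$.

The sign of $\Im t^N$ is constant on $B_j$. If it is positive, then $(x,2p_+(t))\in M_j^\circ$ for all $(x,t)\in B_j$, and we put $e_j=e_-$. If it is negative, then $(x,2p_-(t))\in M_j^\circ$, and we put $e_j=e_+$. By \eqref{eq:Phi} and \eqref{eq:tame},
\[ \Phi(B_j)\subset M_j^\circ+\C e_j, \qquad \Phi(A\cap B_j)\subset M_j^\circ. \]
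Both sets on the right are open. Choose pairwise disjoint bounded open neighbourhoods $\tilde B_j$ of the $B_j$ whose closures are mapped by $\Phi$ into $M_j^\circ+\C e_j$. Choose open neighbourhoods $\tilde C_j\Subset\tilde B_j\cap\Phi^{-1}(M_j^\circ)$ of the sets $A\cap B_j$.

All these choices are now fixed. By hypothesis, there are foliations $\F_j$ near the compact sets $M_j\cup\overline{\Phi(\tilde B_j)}$ with $\F_j=\theta_j^*\F$ near $M_j$, where $\theta_j$ is as close to the identity on $M_j$ as we like. Since $\Phi$ is a local biholomorphism and $\tilde C_j$ is relatively compact, $\theta_j$ lifts to a local biholomorphism $\tilde\theta_j:\tilde C_j\to\tilde A$, also as close to the identity as we like, with $\Phi\circ\tilde\theta_j=\theta_j\circ\Phi$. Then
\[ \Phi^*\F_j=\tilde\theta_j^*\,\Phi^*\F \quad\text{on } \tilde C_j. \]
Apply Lemma \ref{l:gluing} to the foliation $\Phi^*\F$ of $\tilde A$ and the foliation of $\bigcup\tilde B_j$ given by the $\Phi^*\F_j$. We obtain a foliation near $L$ that equals $(\Phi\circ\alpha)^*\F$ near $A$, with $\alpha$ as close to the identity as we like. On $K$ we have $\Pi=\id$, so \eqref{eq:tame} gives $|\Phi\circ\alpha-\id|<\eta$ there when $\alpha$ is close enough to the identity.
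\end{proof}

We now treat polydiscs by induction on the number of variables that are not confined to small discs. The induction requires the small radius to be uniform under tilting, so we work with compact families of coordinate systems.

\begin{lemma}
\label{l:strips}
Let $1\leq k\leq n$ and let $\F$ be a foliation of an open set $W\subset\C^n$. Let $\mathscr A$ be a compact set of affine automorphisms of $\C^n$ such that $a(\D^k\times\{0\})\subset W$ for all $a\in\mathscr A$. Then there is $\epsilon>0$ such that for every $a\in\mathscr A$, the foliation $a^*\F$ is defined near $\D^k\times\D_\epsilon^{n-k}$ and extends approximately from this set to $\D^{k-1}\times\C\times\D_\epsilon^{n-k}$.
\end{lemma}

\begin{proof}
We shall apply Lemma \ref{l:radial} to $a^*\F$, with $t$ the $k^\textrm{th}$ coordinate and
\[ L=\D^{k-1}\times\D_R\times\D_\epsilon^{n-k}, \qquad R>1. \]
It suffices to find $\epsilon$, independent of $a$, for which the hypothesis on the slices holds.

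Let $k=1$. By Proposition \ref{p:extension}(3), finitely many open balls cover the compact set $\bigcup_a a(\D\times\{0\})$, such that $\F$ extends approximately to $\C^n$ from the closure of each. If $\epsilon$ is small, then for all $a\in\mathscr A$ and $\tau\in\D$, the image under $a$ of $(\tau+\D_{2\epsilon})\times\D_{2\epsilon}^{n-1}$ lies in one of these balls. So the hypothesis holds with $v=0$.

Let $k\geq2$ and assume the lemma for $k-1$. Write the coordinates as
\[ (x',z,t,x'')\in\C^{k-2}\times\C\times\C\times\C^{n-k}, \]
and use the maximum norm on $\C^{k-2}$ and $\C^{n-k}$. Choose $r\in(1,2)$ and $\delta_0>0$ such that $a(\D_r^{k-1}\times\D_{1+2\delta_0}\times\{0\})\subset W$ for all $a\in\mathscr A$. For $|\tau|=1$ and $-\delta_0\leq\delta\leq\delta_0$, let
\[ b_{\tau,\delta}(x',z,t,x'')=(rx',\,rz,\,\tau+\delta rz+t,\,x''). \]
The maps $a\circ b_{\tau,\delta}$ form a compact set of affine automorphisms, each taking $\D^{k-1}\times\{0\}$ into $W$. By the inductive hypothesis, there is $\epsilon_0>0$ such that for all $a$, $\tau$, and $\delta$, the foliation $a^*\F$ is defined near
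\[ M_{\tau,\delta}=\{|x'|\leq r,\ |z|\leq r,\ |t-\tau-\delta z|\leq\epsilon_0,\ |x''|\leq\epsilon_0\} \]
and extends approximately from $M_{\tau,\delta}$ to $M_{\tau,\delta}+\C(0,1,\delta,0)$.

Now fix $\delta=\min(\delta_0,\epsilon_0/2)$. Take $\epsilon\in(0,\epsilon_0)$ so small that $a(\D^k\times\D_\epsilon^{n-k})\subset W$ for all $a$. Then $M_\tau=M_{\tau,\delta}\cap M_{\tau,-\delta}$ is a neighbourhood of the slice $\D^{k-1}\times\{\tau\}\times\D_\epsilon^{n-k}$. Let $v$ be the vector with $z$-coordinate $1/\delta$ and all other coordinates zero. Then $\C e_\pm=\C(0,1,\pm\delta,0)$, so the hypothesis of Lemma \ref{l:radial} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Runge}]
We prove the following statement by induction on $m=0,\ldots,n$. The case $m=n$ is the theorem.

\smallskip\noindent
\textbf{Claim.} If $C\subset\C^m$ is compact and convex and $P\subset\C^{n-m}$ is a closed polydisc, then every foliation near $C\times P$ extends approximately from $C\times P$ to $\C^n$.

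\smallskip
For $m=0$, Lemma \ref{l:strips} with $k=n$ allows us to enlarge any one factor of a polydisc as much as we like. We enlarge the factors in turn.

Let $m\geq1$ and assume the claim for $m-1$. Let $C_r$ be the closed Euclidean $r$-neighbourhood of $C$. It suffices to show, for every $r>0$, that every foliation $\F$ near $C_r\times P$ extends approximately to $C_{\sqrt2\,r}\times P$. Indeed, starting with a small $r$ and iterating, we then pass from $C\times P$ to a polydisc containing it, and the case $m=0$ applies.

Let $\langle\cdot,\cdot\rangle$ be the real Euclidean inner product on $\C^m$ and let $h(a)=\max_{z\in C}\langle z,a\rangle$. The set $C_r$ is the intersection of the half-spaces $\{\langle z,a\rangle\leq h(a)+r\}$, $|a|=1$. By compactness, we can choose finitely many of them, say $H_1,\ldots,H_l$ with unit normals $a_1,\ldots,a_l$, such that $\F$ is defined near $Q_0\times P$, where
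\[ Q_j=C_{\sqrt2\,r}\cap H_{j+1}\cap\cdots\cap H_l, \qquad j=0,\ldots,l. \]
We have $C_r\subset Q_0$, $Q_{j-1}=Q_j\cap H_j$, and $Q_l=C_{\sqrt2\,r}$. It remains to show that every foliation near $Q_{j-1}\times P$ extends approximately to $Q_j\times P$.

Let $z\in Q_j\setminus H_j$, and let $z'=z-\lambda a_j$, $\lambda>0$, be its orthogonal projection onto $\partial H_j$. We check that $z'\in Q_j$. Write $z=z_0+y$ with $z_0\in C$ and $|y|\leq\sqrt2\,r$, and put $y'=y-\lambda a_j$. Then
\[ \langle y',a_j\rangle=h(a_j)+r-\langle z_0,a_j\rangle\geq r. \]
Hence $|y'|\leq|y|$, so $z'\in C_{\sqrt2\,r}$. Let $i>j$. If $\langle a_i,a_j\rangle\geq0$, then $\langle z',a_i\rangle\leq\langle z,a_i\rangle$, so $z'\in H_i$. Otherwise $|a_i+a_j|<\sqrt2$, so
\[ \langle y',a_i\rangle=\langle y',a_i+a_j\rangle-\langle y',a_j\rangle<2r-r=r, \]
and again $z'\in H_i$.

Take unitary affine coordinates $(x',\zeta)$ on $\C^m$ in which $H_j=\{\Re\zeta\leq0\}$. Replace $\zeta$ by $t=e^{\mu\zeta}$, with $\mu>0$ so small that this is a change of coordinates near $Q_j$. In the new coordinates, $L=Q_j\times P$ is a Stein compact and $K=L\cap\{|t|\leq1\}$ is $Q_{j-1}\times P$. The projection $z\mapsto z'$ becomes $\Pi$, so $\Pi(L)\subset L$. A nonempty slice $K\cap\{t=\tau\}$ is the product of a compact convex subset of $\C^{m-1}$, the point $\tau$, and $P$. It has arbitrarily small compact neighbourhoods that are products of a convex subset of $\C^{m-1}$ and a polydisc in $\C^{n-m+1}$. By the inductive hypothesis, Lemma \ref{l:radial} applies with $v=0$.
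\end{proof}

\section{Oka principle for pseudogroups}
\label{s:Oka}

\noindent
In this section, $\Gamma$ is $n$-entire and $X$ is a Stein manifold of dimension $n$. Let $K\subset L$ be compact subsets of $X$ and let $\bF$ be a formal $\Gamma$-foliation of $X$ that is holomorphic near $K$. We say that $\bF$ \emph{can be made holomorphic on $L$ relative to $K$} if for every $\eta>0$, there is a homotopy of $\bF$ over $X$ with the following two properties.
\begin{itemize}
\item It ends in a formal $\Gamma$-foliation that is holomorphic near $L$.
\item Over a neighbourhood of $K$, it is $\theta_s^*\bF$ for a continuous family of local biholomorphisms $\theta_s$, with $\theta_0=\id$ and $d(\theta_s,\id)<\eta$ on $K$.
\end{itemize}
We may always decrease $K$, and such deformations may be performed one after another, as in Proposition \ref{p:extension}(2).

\begin{lemma}
\label{l:noncritical}
Let $\rho$ be a smooth strictly plurisubharmonic function on an open subset of $X$. Let $c<c'$ be such that $L=\{\rho\leq c'\}$ is compact and $\rho$ has no critical values in $[c,c']$. If $\bF$ is holomorphic near $K=\{\rho\leq c\}$, then it can be made holomorphic on $L$ relative to $K$.
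\end{lemma}

\begin{proof}
Choose $c^+\in(c,c')$ such that $\bF$ is a $\Gamma$-foliation $\F$ near $K^+=\{\rho\leq c^+\}$. The set $L$ is obtained from $K^+$ by attaching finitely many convex bumps \cite[Section 5.10]{Forstneric2017}. Each step passes from a set $A$ to $A\cup B$, where $(A,B)$ is a Cartan pair and $B$ lies in a coordinate neighbourhood in which $A\cap B$ is convex.

Given a $\Gamma$-foliation near $A$, apply Theorem \ref{t:Runge} to a compact convex neighbourhood of $A\cap B$ in its domain. This gives a $\Gamma$-foliation of a fixed neighbourhood of $B$ that satisfies the hypothesis of Lemma \ref{l:gluing}. So every $\Gamma$-foliation near $A$ extends approximately to $A\cup B$. Hence there is a $\Gamma$-foliation $\F'$ near $L$ with $\F'=\theta^*\F$ near $K^+$, where $\theta$ is as close to the identity on $K^+$ as we like.

Embed $X$ in an affine space, and let $r$ be a holomorphic retraction of a neighbourhood of $X$ onto $X$. The maps $\theta_s=r\circ((1-s)\id+s\theta)$ are local biholomorphisms near $K$, close to the identity. By Lemma \ref{l:homotopy}(1), the homotopy $\theta_s^*\F$ extends to a homotopy of $\bF$ over $X$. Its end agrees with $\F'$ near $K$. The gradient flow of $\rho$ deforms a neighbourhood of $L$ into any given neighbourhood of $K$, fixing a smaller one. So by Lemma \ref{l:homotopy}(2) and (1), a further homotopy, constant near $K$, ends in a formal $\Gamma$-foliation equal to $\F'$ near $L$.
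\end{proof}

The next lemma adapts the treatment of handles in \cite{Forstneric2003, Forstneric2004}. It relies on two known theorems. The first is Gromov's convex integration theorem: open ample first-order relations satisfy the relative h-principle \cite[Section 2.4]{Gromov1986}. The second is the Mergelyan theorem on handlebodies (\cite[Theorem 3.2]{Forstneric2004}; see also \cite[Section 3.8]{Forstneric2017}). It concerns sets $A$ and $E$ as in the lemma, and a smooth map from a neighbourhood of $A\cup E$ into a complex manifold that is holomorphic near $A$ and $\bar\partial$-flat to high order along $E$. Such a map can be approximated, together with its differential at all points of $A\cup E$, by maps holomorphic near $A\cup E$.

\begin{lemma}
\label{l:handle}
Let $A\subset X$ be a compact strictly pseudoconvex domain, possibly empty, and let $E$ be a smooth totally real closed disc attached to $A$, such that $A$ and $A\cup E$ are holomorphically convex. Let $K$ be a Stein compact in the interior of $A$. If $\bF$ is holomorphic near $A$, then it can be made holomorphic on $A\cup E$ relative to $K$.
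\end{lemma}

\begin{proof}
By Lemma \ref{l:homotopy}(1), we may work over a neighbourhood of $A\cup E$. We use Haefliger's graph of the cocycle $(U_i,f_i,\gamma_{ij})$ underlying $\bF$ \cite{Haefliger1971}. It is the Hausdorff manifold $Z$ obtained, after shrinking the cover, by gluing small neighbourhoods of the graphs of the $f_i$ in $U_i\times Y$. The gluing maps are locally of the form $(x,y)\mapsto(x,\gamma(y))$ with $\gamma\in\Gamma$, so they are holomorphic even though the $f_i$ are only continuous.

Thus $Z$ is a complex manifold with a holomorphic submersion $\pi$ to $X$, and the projections to $Y$ define a $\Gamma$-foliation $\H$ of $Z$. We have $TZ=T\H\oplus\nu_\H$, where $\nu_\H=\ker d\pi$. The $f_i$ define a continuous section $\sigma$ of $\pi$, holomorphic near $A$. The formal $\Gamma$-foliation $\bF$ consists of the cocycle $\sigma^*\H$ and an epimorphism $\phi:TX\to\sigma^*\nu_\H$. A homotopy of the pair $(\sigma,\phi)$ gives a homotopy of $\bF$. For a smooth map $\sigma$ into $Z$, let $\nabla\sigma$ be the $\nu_\H$-component of $d\sigma$. Near $A$ we have $\phi=\nabla\sigma$.

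Write $TX\vert E=(TE\otimes\C)\oplus F$ for a complex subbundle $F$. Consider pairs $(\sigma,\lambda)$, where $\sigma$ is a section over $E$ and $\lambda:F\to\sigma^*\nu_\H$ is complex linear. Impose the condition that the complexification of $\nabla\sigma\vert TE$ and $\lambda$ together define an epimorphism. This is an open first-order relation. If we vary one partial derivative of $\sigma$ and fix the remaining data, the admissible values in $\C^q$ form the empty set, the complement of a complex hyperplane, or all of $\C^q$. So the relation is ample. (In the smooth category, we may identify $\pi$ near the section with a vector bundle.) Our pair $(\sigma,\phi)$ gives a formal solution, which is a true solution near $A\cap E$.

By convex integration, after a homotopy that is constant near $A$, we may assume that $\sigma$ is smooth on $E$ and that $\phi=\nabla\sigma$ on $TE$. Since $E$ is totally real, we can then change $\sigma$ off $A\cup E$ so that it is smooth, still holomorphic near $A$, and $\bar\partial$-flat to high order along $E$, with $\nabla\sigma=\phi$ on $TX\vert E$.

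The Mergelyan theorem gives a holomorphic map $\sigma_1$ from a neighbourhood of $A\cup E$ to $Z$ whose $1$-jet is close to that of $\sigma$ on $A\cup E$. It is transverse to $\H$ near $A\cup E$, so $\sigma_1^*\H$ is a $\Gamma$-foliation there. Join $\sigma$ to $\sigma_1$ by smooth maps $\sigma_s$ whose $1$-jets remain close on $A\cup E$. By Siu's theorem \cite{Siu1976}, $\sigma(K)$ has a Stein neighbourhood in $Z$. Using a holomorphic retraction, as in the previous proof, and a cut-off function, we can take the $\sigma_s$ to be holomorphic on a fixed neighbourhood of $K$. The maps $\sigma_s$ and the complex linear parts of $\nabla\sigma_s$ give a homotopy from $\bF$ to $\sigma_1^*\H$ near $A\cup E$.

It remains to see that this homotopy has the required form near $K$. By Cartan's Theorem A, finitely many holomorphic vector fields tangent to $\H$ span $T\H$ near $\sigma(K)$. Composing their flows, we obtain a holomorphic map $e$ from a neighbourhood of $K\times\{0\}$ in $X\times\C^l$ to $Z$, such that $e(x,0)=\sigma(x)$ and $e(x,\cdot)$ takes values in a leaf. Since $\sigma$ is transverse to $\H$, the derivative of $e(x,\cdot)$ at $0$ maps $\C^l$ onto the normal space of the image of $\sigma$. Over a Stein neighbourhood of $K$, choose a holomorphic complement to the kernel of this epimorphism. The restriction of $e$ to the complement maps a neighbourhood of $K\times\{0\}$ biholomorphically onto a neighbourhood of $\sigma(K)$. Let $r$ be its inverse followed by the projection to $X$. Then $r\circ\sigma=\id$ and $\H=r^*\sigma^*\H$ near $\sigma(K)$. Hence, near $K$, our homotopy is $\theta_s^*\bF$ with $\theta_s=r\circ\sigma_s$. These maps are holomorphic and as close to the identity as we like on a fixed neighbourhood of $K$, so they are local biholomorphisms near $K$.
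\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\bF$ be a formal $\Gamma$-foliation of $X$ that is holomorphic near the $\O(X)$-convex compact set $K$, which may be empty. Choose a strictly plurisubharmonic Morse exhaustion $\rho$ such that $0$ is a regular value, $K\subset\{\rho<0\}$, and $\bF$ is holomorphic near $\{\rho\leq0\}$. We may assume that each critical level contains one critical point, near which $\rho$ has quadratic normal form.

We recall how a critical value $b$ is crossed (\cite[Lemma 6.7]{Forstneric2003}; see also \cite[Section 3.11]{Forstneric2017}). For small $c>0$, there are $c_1\in(0,c)$, a totally real disc $E$ attached to $A=\{\rho\leq b-c_1\}$ as in Lemma \ref{l:handle}, and a strictly plurisubharmonic function $\tilde\rho$ on $\{\rho<b+3c\}$ without critical values in $(0,2c]$, such that
\begin{gather*}
\{\rho\leq b-c\}\subset\{\tilde\rho\leq0\}\subset A\cup E,\\
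\{\rho\leq b+c\}\subset\{\tilde\rho\leq2c\}\Subset\{\rho<b+3c\}.
\end{gather*}
Consider a formal $\Gamma$-foliation that is holomorphic near $\{\rho\leq b-c\}$. Relative to this set, Lemma \ref{l:noncritical} makes it holomorphic on $A$, and Lemma \ref{l:handle} then makes it holomorphic on $A\cup E$. It is now holomorphic near $\{\tilde\rho\leq\epsilon\}$ for some $\epsilon>0$. Lemma \ref{l:noncritical}, applied to $\tilde\rho$, makes it holomorphic on $\{\rho\leq b+c\}$.

Choose regular values $0=b_0<b_1<\cdots$ tending to infinity and let $K_j=\{\rho\leq b_j\}$. By the above and Lemma \ref{l:noncritical}, every formal $\Gamma$-foliation that is holomorphic near $K_j$ can be made holomorphic on $K_{j+1}$ relative to $K_j$. Starting with $\bF_0=\bF$, we obtain formal $\Gamma$-foliations $\bF_j$, holomorphic near $K_j$, and homotopies from $\bF_j$ to $\bF_{j+1}$. The $j^\textrm{th}$ homotopy equals $\theta_{j,s}^*\bF_j$ on a neighbourhood $U_j$ of $K_j$, with $d(\theta_{j,s},\id)<\eta_j$ on $K_j$. The number $\eta_j>0$ may be chosen after the previous steps have been completed. Running the $j^\textrm{th}$ homotopy over $[j,j+1]$, we get a homotopy parametrised by $[0,\infty)$.

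Let $\theta_j=\theta_{j,1}$. For $i\leq j$ and $s\in[0,1]$, let
\[ \Theta_{i,j+s}=\theta_i\circ\cdots\circ\theta_{j-1}\circ\theta_{j,s}. \]
After the $i^\textrm{th}$ step, fix an open neighbourhood $V_i$ of $K_i$ that is relatively compact in $U_i$ and in the interior of $K_{i+1}$. By the Cauchy estimates, we can choose the later $\eta_j$ so small that the maps $\Theta_{i+1,u}$, $u\geq i+1$, take $V_i$ into a fixed compact subset of $U_i$ and converge on $V_i$ in the $\mathscr C^1$ sense, as $u\to\infty$, to a local biholomorphism. This imposes finitely many conditions on each $\eta_j$.

The maps $\Theta_{i,u}=\theta_i\circ\Theta_{i+1,u}$ then converge on $V_i$ to a local biholomorphism $\Theta_{i,\infty}$. Over $V_i\times[i,\infty)$, our homotopy is $\Theta_{i,u}^*\bF_i$, and this formula extends it to $u=\infty$. The extensions for different $i$ agree because $\bF_{i+1}=\theta_i^*\bF_i$ on $U_i$. We thus have a homotopy, parametrised by $[0,\infty]$, from $\bF$ to a $\Gamma$-foliation $\F'$ of $X$. Near $K_0$, we have $\F'=\Theta_{0,\infty}^*\bF$. If the $\eta_j$ are small, $\Theta_{0,\infty}$ is close to the identity on $K_0$, and hence injective near $K$.

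For the converse, let $y\in Y$. Take a submersion $f$ from a ball about $0\in\C^n$ to $Y$ with $f(0)=y$, and let $K$ be a smaller closed ball about $0$. Pull back the $\Gamma$-foliation defined by $f$ by a continuous map from $\C^n$ into the first ball that is the identity near $K$. Using the standard trivialisation of $T\C^n$, we get a formal $\Gamma$-foliation of $\C^n$. The conclusions of the theorem give a $\Gamma$-foliation of $\C^n$ with the chart $f\circ\theta$ near $K$. If $\theta$ is close to the identity, then $0\in\theta(K)$, so this chart takes the value $y$.
\end{proof}

\section{Foliations, contact structures, and equivariant maps}
\label{s:applications}

\noindent
We begin with the pseudogroup of Example \ref{e:basic}(a), which is $n$-entire for all $n\geq q$. Foliations now have their usual meaning and are nonsingular.

\begin{corollary}
\label{c:foliations}
Let $X$ be a Stein manifold and let $F\subset TX$ be a continuous complex subbundle of corank $q$. Then $F$ is homotopic, through such subbundles, to the tangent bundle of a holomorphic foliation if and only if $TX/F$ is isomorphic to the normal bundle of a continuous Haefliger cocycle of codimension $q$.
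\end{corollary}

\begin{proof}
Necessity is clear. Conversely, the cocycle and the projection $TX\to TX/F$ form a formal $\Gamma$-foliation. Apply the Main Theorem and take the kernels of the epimorphisms along the homotopy.
\end{proof}

The condition in the corollary says that the classifying map of $TX/F$ lifts from $B\mathrm{GL}(q,\C)$ to Haefliger's classifying space $B\Gamma_q^\C$ \cite{Haefliger1971}. The homotopy fibre of $B\Gamma_q^\C\to B\mathrm{GL}(q,\C)$ is $q$-connected \cite{Landweber1974, Adachi1979}, and it is $2$-connected when $q=1$ \cite{HS1982}. A Stein manifold of dimension $n$ has the homotopy type of a CW complex of dimension at most $n$. Obstruction theory now gives the following result.

\begin{corollary}
Let $X$ be a Stein manifold with the homotopy type of a CW complex of dimension at most $\max(q+1,3)$. Then every complex subbundle of $TX$ of corank $q\geq1$ is homotopic to the tangent bundle of a holomorphic foliation. In particular, this holds for all subbundles when $\dim X=3$.
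\end{corollary}

Here is the Runge theorem in its global form.

\begin{corollary}
Let $\F$ be a holomorphic foliation of a neighbourhood of a compact convex set $K\subset\C^n$. Then there are injective holomorphic maps $\theta$ near $K$, arbitrarily close to the identity on $K$, such that $\theta^*\F$ extends to a nonsingular holomorphic foliation of $\C^n$.
\end{corollary}

\begin{proof}
Extend $\F$ to a formal $\Gamma$-foliation of $\C^n$ as at the end of the proof of the Main Theorem, and apply that theorem.
\end{proof}

A \emph{formal contact structure} on a complex manifold $X$ of odd dimension is a complex hyperplane bundle $\xi\subset TX$ together with a nondegenerate alternating complex bilinear form $\xi\times\xi\to TX/\xi$. A holomorphic contact structure gives one by means of the Lie bracket.

\begin{corollary}
Every formal contact structure on a Stein manifold $X$ is homotopic to a holomorphic contact structure on $X$. A Stein threefold has a holomorphic contact structure if and only if its first Chern class is divisible by $2$.
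\end{corollary}

\begin{proof}
By the main theorem of \cite{Forstneric2020}, after a homotopy, we may assume that the given formal contact structure is a holomorphic contact structure on a domain $h_1(X)$, where $h_s:X\to X$ is a smooth family of embeddings with $h_0=\id$. Choose a continuous family of complex linear isomorphisms $\lambda_s:TX\to h_s^*TX$ with $\lambda_0=\id$.

Let $\Gamma$ be the pseudogroup of Example \ref{e:basic}(b). The contact structure on $h_1(X)$ is a $\Gamma$-foliation, and its pullback by $(h_1,\lambda_1)$ is a formal $\Gamma$-foliation $\bF$ of $X$. Every formal $\Gamma$-foliation of $X$ induces a formal contact structure, since $\Gamma$ preserves the standard one and $\phi$ is an isomorphism. Pulling back by $(h_s,\lambda_s)$ joins the given formal contact structure to the one induced by $\bF$. Now apply the Main Theorem to $\bF$.

In dimension $3$, a formal contact structure is an isomorphism $\Lambda^2\xi\cong TX/\xi$, so its existence implies that $c_1(X)=2c_1(TX/\xi)$. Conversely, let $c_1(X)=2c_1(\Lambda)$ for a line bundle $\Lambda$. Complex vector bundles over a $3$-dimensional CW complex are determined by their rank and first Chern class. So $TX\cong\xi\oplus\Lambda$ with $\xi=\Lambda\oplus\C$, and $\Lambda^2\xi\cong\Lambda$.
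\end{proof}

We now return to equivariant maps in the ordinary sense.

\begin{corollary}
Let a discrete group $G$ act freely and properly by biholomorphisms on an $n$-dimensional complex manifold $P$ with Stein quotient. Let $G$ act by biholomorphisms on a connected complex manifold $Y$, every point of which lies in the image of a holomorphic submersion $\C^n\to Y$. Let $f:P\to Y$ be a continuous $G$-map for which there is an equivariant complex linear epimorphism $TP\to f^*TY$. Then $f$ is homotopic, through continuous $G$-maps, to a holomorphic $G$-submersion.
\end{corollary}

\begin{proof}
Dividing $P$ and $G$ by the kernel of the action on $Y$, we may assume that this action is effective. By Example \ref{e:basic}(c) and Proposition \ref{p:entire}(2), the data define a formal $\Gamma$-foliation of $X=P/G$ for an $n$-entire pseudogroup. The homotopy given by the Main Theorem is a covering of $X\times[0,1]$, necessarily isomorphic to $P\times[0,1]$, together with a continuous $G$-map to $Y$ that ends in a holomorphic submersion.
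\end{proof}

For example, let $X$ be a connected Stein manifold of dimension $n$. A homomorphism from $\pi_1(X)$ to the affine group of $\C^n$ is the holonomy of a holomorphic affine structure on $X$ if and only if the flat bundle defined by its linear part is topologically isomorphic to $TX$.

Finally, we remove the rank condition. The result is the basic Oka principle for maps equivariant with respect to a pseudogroup. Note that $Y$ itself may be hyperbolic: the pseudogroup of all local biholomorphisms of a ball is entire.

\begin{corollary}
Let $\Gamma$ be $n$-entire for some $n$. Then every continuous $\Gamma$-cocycle on a Stein manifold $X$ of any dimension is homotopic to a holomorphic $\Gamma$-cocycle.
\end{corollary}

\begin{proof}
We may assume that $X$ is connected. Let $\nu$ be the normal bundle of the cocycle. By Grauert's Oka principle, $\nu\oplus\C^n$ has the structure of a holomorphic vector bundle. Its total space $X'$ is a Stein manifold of dimension at least $n$. The tangent bundle of $X'$ is isomorphic to the pullback of $TX\oplus\nu\oplus\C^n$, so it maps onto the pullback of $\nu$. Hence the pullback of the cocycle underlies a formal $\Gamma$-foliation of $X'$. Apply Proposition \ref{p:entire}(1) and the Main Theorem, and restrict the resulting homotopy to the zero section.
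\end{proof}

\end{document}
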